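\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sf}{\mathbb{S}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\e}{\varepsilon}
\newcommand{\op}{o_{\mathbb{P}}(1)}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}

\title{Tagged particles in an aggregating gas:\\ a global derivation of the ballistic coagulation equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
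\maketitle

\begin{abstract}
We consider spheres that move freely in the torus, in dimension $d\ge2$, and merge on contact with conservation of mass and momentum. We derive the nonlinear kinetic coagulation equation from this deterministic dynamics in the Boltzmann--Grad limit, for all times. The initial configuration is Poissonian, and its intensity is only assumed to have finite mass and absolute momentum. Every limit of the empirical measure is then a global weak solution. The whole family converges as long as there is a solution with bounded second moment, and hence for all times when the datum is spatially homogeneous with a finite second moment.

The proof inserts tagged aggregates in the gas, too few to act on it or on each other. Their density is compact by velocity averaging, and we show that it can be substituted for the empirical measure in the collision term.
\end{abstract}

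\section{Introduction: model and main results}\label{sec:intro}

\subsection{Mathematical context}

Ballistic aggregation is the simplest mechanical model of a gas whose constituents stick together. Spheres fly along straight lines, and two spheres that touch are replaced by a single one, of the same total volume and momentum. The model was introduced in 1990 by Carnevale, Pomeau and Young~\cite{CPY}. At low density it is expected to obey a kinetic version of Smoluchowski's coagulation equation, which is also used for sprays and aerosols, and on which the predictions for its coarsening are based~\cite{TK}. Escobedo, Lauren\c{c}ot and Mischler constructed global weak solutions of this equation in 2004~\cite{ELM}, and Fournier and Mischler studied its spatially homogeneous version~\cite{FM}.

Coagulation equations have been derived from several \emph{random} dynamics: Brownian particles, by Lang and Nguyen~\cite{LN} and by Hammond and Rezakhanlou~\cite{HR}, and mean-field jump processes, by Norris~\cite{Nor99,Nor00}. Much less is known when the motion is deterministic. Matthies and Theil~\cite{MT10,MT12} treated ballistic annihilation over long times; there a collision removes both particles, so that no trajectory is ever deflected. Nota and Vel\'azquez~\cite{NV} obtained a linear equation for one moving particle that absorbs fixed obstacles. To our knowledge, the nonlinear equation has not been derived from ballistic aggregation, even for short times.

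For elastic collisions, Lanford derived the Boltzmann equation on a short time interval~\cite{Lan}. Deng, Hani and Ma extended his theorem to the lifespan of a regular solution~\cite{DHM}. In 2026 their result was carried over to short-range potentials~\cite{OAI,DJW}, and Qi studied the kinetic limit for singular initial data~\cite{Qi}. These long-time theorems compare the particles with a regular solution that is given in advance. Global weak solutions, in the sense of DiPerna and Lions~\cite{DL}, have been reached from particles with stochastic collisions, by Rezakhanlou~\cite{Rez}.

We derive here the ballistic coagulation equation at the level of weak solutions, with no restriction on the time or on the size of the data, and with no regularity assumption. Our approach has points in common with the analysis by Foug\`eres~\cite{Fou} of a mixture in which a population of tagged particles is much more dilute than the surrounding gas. Using an expansion in dynamics trees, he shows that the tagged particles do not interfere with one another, so that their statistics are those of independent particles in a bath. Here we consider a bath that is unknown, namely the aggregating gas itself. A tagged aggregate is inserted with its whole history, and survives if it meets nothing. Since a real aggregate has never touched the rest of the gas either, real and tagged aggregates have the same statistics. The density of the tagged ones is a function, to which velocity averaging applies. The argument closes for all times because of one geometric fact: the cross-section of a large aggregate is small compared with its mass.

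The description of a gas by autonomous clusters is taken from~\cite{PSW,BGSS}, where it is applied to elastic spheres, rigorously for short times in~\cite{BGSS}. The tagged density is a conditional intensity in the sense of Papangelou~\cite{Pap}. The compactness argument goes back to~\cite{GLPS,DL}, and its use for particle systems to~\cite{Rez}. Our uniqueness result is a spatially inhomogeneous version of a theorem of Norris~\cite{Nor99,Nor00}.

The rest of Section~\ref{sec:intro} presents the model and the results. Section~\ref{sec:tagged} constructs the tagged density and finds its equation. It relies on three geometric estimates, whose proofs are postponed to Section~\ref{sec:geom}. Section~\ref{sec:proof} passes to the limit. An appendix contains the analysis of the kinetic equation.

\subsection{Microscopic aggregation model}\label{sec:model}

Let $d\ge 2$, and let $\T^d$ be the unit torus. A particle has a position $x\in\T^d$ and a state $y=(m,v)\in Y=\N^*\times\R^d$, made of its mass and its velocity. It occupies the closed ball of centre $x$ and radius $\e r$, where $r=m^{1/d}$. Primes and subscripts on $m,v,r$ follow those on $y$. The symbol $\mathrm{d}y$ stands for the product of the counting and Lebesgue measures.

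Particles move freely as long as their balls are disjoint. Two intersecting particles are replaced by one particle of state
\begin{equation}\label{eq:merge}
y\oplus y'=\Bigl(m+m',\ \frac{mv+m'v'}{m+m'}\Bigr),
\end{equation}
located at their centre of mass on the shortest segment joining them. The new ball may intersect other ones. In that case mergers go on at the same instant, until all balls are disjoint. The same is done at time $0$. When several pairs intersect, the pair with the largest relative speed merges first. Ties occur only for a null set of initial velocities. Each merger lowers the number of particles, so the dynamics is defined for all times.

A particle is made of a set of initial particles, its \emph{leaves}. It is \emph{born} at the merger that creates it, or at time $0$ if it is an initial particle. A merger is \emph{regular} if both parents were born strictly before it, and \emph{instantaneous} otherwise. Since the priority of a pair depends on that pair only, the dynamics has the following property.
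\begin{quote}
\textbf{Locality.} Split the initial particles into two groups. Until a merger joins the two groups, each of them evolves as if the other were absent.
\end{quote}
In particular the history of a particle, up to its birth, is a function of its leaves alone. We shall often use the weight
\begin{equation}\label{eq:W}
W(y)=m(1+|v|),\qquad\text{which satisfies}\qquad W(y\oplus y')\le W(y)+W(y').
\end{equation}

\subsection{Statistical grand canonical description}

We work in the Boltzmann--Grad scaling $\mu\e^{d-1}=1$. The initial configuration $\omega$ is a Poisson process on $\T^d\times Y$ of intensity $\mu f_0\dd x\dd y$, where $f_0\ge0$ is measurable and
\begin{equation}\label{eq:data}
S_0=\int W f_0\dd x\dd y<\infty .
\end{equation}
For $t>0$, the empirical measure is
\[
\pi^\e_t=\frac1\mu\sum_{P}\delta_{(x_P(t),y_P)},
\]
where $P$ runs over the particles present just before time $t$. We write $\op$ for a quantity that tends to $0$ in probability as $\e\to0$. By \eqref{eq:W} and the law of large numbers,
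\begin{equation}\label{eq:S}
\sup_{t>0}\pi^\e_t[W]\le S:=\frac1\mu\sum_{(x,y)\in\omega}W(y)=S_0+\op .
\end{equation}

\subsection{Kinetic coagulation equation}

For $n\in\Sf^{d-1}$, define the cross-section and the coagulation kernel by
\begin{equation}\label{eq:K}
\begin{aligned}
B(y,y',n)&=(r+r')^{d-1}\bigl((v-v')\cdot n\bigr)_-,\\
K(y,y')&=\int B(y,y',n)\dd n=\kappa_{d-1}(r+r')^{d-1}|v-v'|,
\end{aligned}
\end{equation}
where $\kappa_{d-1}$ is the volume of the unit ball of $\R^{d-1}$. Note that $K\le C\,W(y)W(y')$. The expected limit equation is
\begin{equation}\label{eq:coag}
\partial_tf+v\cdot\nabla_xf=Q^+(f,f)-\nu(f)f,\qquad f(0)=f_0 .
\end{equation}
Here $\nu(f)(y)=\int K(y,y')f(y')\dd y'$, and
\[
Q^+(f,g)(y)=\frac12\sum_{m'+m''=m}\int_{\R^d}K(y',y'')f(y')g(y'')\dd\xi,\qquad v'=v+\frac{m''}m\xi,\quad v''=v-\frac{m'}m\xi .
\]
In this formula $y'\oplus y''=y$, and $(v,\xi)\mapsto(v',v'')$ has Jacobian $1$.

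\begin{defi}
A \emph{solution} of \eqref{eq:coag} on $[0,T]$ is a measurable $f\ge0$ such that $\sup_{t\le T}\int Wf(t)<\infty$ and, for every $t\le T$ and almost every $(X,y)$,
\begin{equation}\label{eq:mild}
f^\sharp(t)=f_0\,e^{-\int_0^t\nu(f)^\sharp}+\int_0^tQ^+(f,f)^\sharp(u)\,e^{-\int_u^t\nu(f)^\sharp}\dd u ,
\end{equation}
where $h^\sharp(t)=h(t,X+tv,y)$. A solution is \emph{strong} if
\begin{equation}\label{eq:strong}
\int_0^T\Bigl\|\int W^2f(t,\cdot,y)\dd y\Bigr\|_{L^\infty(\T^d)}\dd t<\infty .
\end{equation}
\end{defi}
For a solution, both collision terms are integrable on each mass level, and \eqref{eq:coag} holds in the sense of distributions (Appendix~\ref{app}).

\subsection{Main results: global derivation and law of large numbers}

Finite measures on $\T^d\times Y$ are given the topology of weak convergence against bounded continuous functions.

\begin{theo}[Global derivation]\label{theo:global}
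Assume \eqref{eq:data}. From every sequence $\e\to0$ one can extract a subsequence along which the finite-dimensional distributions of $(\pi^\e_t)_{t>0}$ converge to those of $(f(t)\dd x\dd y)_{t>0}$, where $f$ is almost surely a solution of \eqref{eq:coag} on every interval $[0,T]$.
\end{theo}

\begin{theo}[Law of large numbers]\label{theo:lln}
Assume \eqref{eq:data}, and suppose that \eqref{eq:coag} has a strong solution $\bar f$ on $[0,T]$. Then $\pi^\e_t\to\bar f(t)\dd x\dd y$ in probability as $\e\to0$, for every $t\in(0,T]$. A strong solution exists
\begin{enumerate}
\item[(i)] for every $T$, if $f_0$ does not depend on $x$ and $\int W^2f_0\dd y<\infty$;
\item[(ii)] for some $T>0$, if $f_0(x,y)\le F_0(y)$ with $\int e^{\lambda W}F_0\dd y<\infty$ for some $\lambda>0$.
\end{enumerate}
\end{theo}

Case (i) covers the standard experiment, with identical spheres, uniform positions and Maxwellian velocities. For general data we do not know whether solutions are unique, so the limit in Theorem~\ref{theo:global} might be random or depend on the subsequence. We obtain no rate of convergence. The method does not extend as it stands to elastic spheres, because a cluster of $k$ such spheres has a cross-section proportional to $k$.

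\section{Tagged particles in the aggregating gas}\label{sec:tagged}

We fix a time $T$ and an integer $A\ge1$, and set
\[
E_A=\{(x,y):\ f_0(x,y)\le A,\ W(y)\le A\},\qquad f_0^A=f_0\ind_{E_A},\qquad Y_A=\{m\le A,\ |v|\le A\}.
\]
A particle is \emph{$A$-tame} if its mass is at most $A$, its leaves lie in $E_A$, and all the mergers of its history are regular. Its state then lies in $Y_A$. Constants $C$ may depend on $d$, $T$, $A$ and the test functions, but never on $\e$ or $\omega$.

\subsection{Dynamics trees}\label{sec:trees}

A \emph{tree} $\gamma$, with its state $y_\gamma$ and birth time $b_\gamma$, is defined recursively. Either it is a leaf $y\in Y$, and then $y_\gamma=y$ and $b_\gamma=0$. Or it is a quadruple $(\gamma',\gamma'',u,n)$, with $u>\max(b_{\gamma'},b_{\gamma''})$ and $n\in\Sf^{d-1}$, and then $y_\gamma=y_{\gamma'}\oplus y_{\gamma''}$ and $b_\gamma=u$. Trees carry the measure given in these two cases by
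\begin{equation}\label{eq:treemeas}
\mathrm{d}\gamma=\mathrm{d}y,\qquad \mathrm{d}\gamma=\tfrac12B(y_{\gamma'},y_{\gamma''},n)\dd\gamma'\dd\gamma''\dd u\dd n .
\end{equation}
Let $\cG_A(t)$ be the set of trees with $b_\gamma<t$ and $m_\gamma\le A$, all of whose leaves satisfy $W\le A$. It has finite measure.

Given $\alpha=(\gamma,x)$, we build a history backwards in time. The root is at $x$ at time $t$, and each node moves freely with its own velocity. If a node is at $p$ at its birth time, its parents, of states $y'$ and $y''$, are placed at that time at $p+\e a'n$ and $p-\e a''n$, where
\[
a'=\frac{m''}{m'+m''}(r'+r''),\qquad a''=\frac{m'}{m'+m''}(r'+r'').
\]
They are then in contact, with centre of mass $p$, and they approach each other whenever $B>0$.

We call \emph{piece} a ball moving freely during a time interval $[t_1,t_2)$, and \emph{probe} a finite family of pieces. A \emph{closed} piece is the same ball considered on $[t_1,t_2]$. The nodes of $\gamma$, each followed from its birth until it merges (until $t$ for the root), form a probe $\cT_t(\alpha)$, the \emph{tube} of $\alpha$. Let $(x_i,y_i)$ be the leaves at time $0$, and set
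\[
F_A(\alpha)=\prod_if_0^A(x_i,y_i)\le A^A,\qquad \mathrm{d}\Lambda_A(\alpha)=F_A(\alpha)\dd\gamma\dd x\quad\text{on }\cG_A(t)\times\T^d .
\]

The choice of \eqref{eq:treemeas} comes from the classical change of variables used in \cite[Section~2.6]{Fou}. If two free balls come into contact at time $u$, with normal $n$, their relative position at time $0$ is $X=\e(r+r')n-u(v-v')$, and
\begin{equation}\label{eq:jac}
\mathrm{d}X=\mu^{-1}B(y,y',n)\dd u\dd n .
\end{equation}

A tame particle $P$ present just before $t$ has a parameter $\alpha(P)$, defined up to the order of the parents at each node. Let $R(\alpha_1,\dots,\alpha_j)$ be the event that, when the leaves of $\alpha_1,\dots,\alpha_j$ are added to $\omega$, they follow exactly the tubes $\cT_t(\alpha_i)$ on $[0,t)$. For a bounded function $\Phi$ that does not depend on the order of the parents,
\begin{multline}\label{eq:mecke}
\E\sum_{P_1,\dots,P_j}\Phi\bigl(\alpha(P_1),\dots,\alpha(P_j);\omega\bigr)\\
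=\mu^j\int\E\Bigl[\ind_{R(\alpha_1,\dots,\alpha_j)}\Phi\bigl(\alpha_1,\dots,\alpha_j;\omega\cup\alpha_1\cup\dots\cup\alpha_j\bigr)\Bigr]\prod_{i}\mathrm{d}\Lambda_A(\alpha_i).
\end{multline}
The sum runs over distinct $A$-tame particles, and $\omega\cup\alpha$ is $\omega$ with the leaves of $\alpha$ added. To see this, apply the multivariate Mecke formula \cite[Theorem~4.4]{LP} to the sets of leaves. A set of $k$ leaves comes with the factor $\mu^k/k!$. By locality, its history is that of the set left alone, so \eqref{eq:jac} can be used at each of its $k-1$ mergers, which gives $\mu^{1-k}$. Finally, the sum over labelled binary trees, divided by $k!$, equals the sum over ordered unlabelled trees with a factor $\frac12$ per merger.

\subsection{Discarding cycles, jumps and large aggregates}\label{sec:discard}

We state here three estimates, which are proved in Section~\ref{sec:geom}. The first one says that a typical tree is a true history.

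\begin{prop}[Cycles are rare]\label{prop:cycles}
Fix $u>0$. The following holds for almost every pair of trees $(\gamma',\gamma'')$ born before $u$, and every $n$ with $B(y_{\gamma'},y_{\gamma''},n)>0$. If the roots are put in contact at time $u$ with normal $n$, and if $\e$ is small enough, then this is the only contact between the closed pieces of $\gamma'$ and those of $\gamma''$ during $[0,u]$.

Consequently, almost every tree is \emph{admissible} for $\e$ small enough, in the sense that its leaves, left alone, follow its tube.
\end{prop}

The second estimate concerns the discontinuities of the gas. Let $O_t(r)$ be the union of the balls of radius $\e(r_P+r)$ centred at all the particles $P$ that exist at time $t$, including those that appear or disappear at that instant. Let $O_{t-}(r)$ be the same union, restricted to the particles born before $t$; in particular $O_{0-}(r)=\emptyset$. A probe is \emph{exceptional} for $\omega$ if one of its closed pieces has its first contact with the gas either at an endpoint of its time interval or at a merger time of $\omega$.

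\begin{prop}[Jumps are rare]\label{prop:jumps}
For $r\le A^{1/d}$,
\begin{equation}\label{eq:jumps}
\sup_t|O_t(r)|+\sum_{t\ge0}|O_t(r)\setminus O_{t-}(r)|\le\delta_\e:=C\e S\log(2+\mu S)=\op .
\end{equation}
Consequently $\int\mathbb{P}\bigl(\cT_t(\gamma,x)\text{ is exceptional}\bigr)\dd x\to0$, uniformly in $\gamma\in\cG_A(t)$.
\end{prop}

The third estimate bounds the flux carried by all the other particles, with no information on their positions.

\begin{prop}[Tame particles carry the flux]\label{prop:tame}
There are numbers $\eta(A)$, tending to $0$ as $A\to\infty$, such that
\[
\sup_{0<t\le T}\ \frac1\mu\sum_{P\text{ not $A$-tame}}m_P^{1-1/d}(1+|v_P|)\le\eta(A)+\op ,
\]
where the sum runs over the particles present just before $t$.
\end{prop}

\subsection{Density of the tagged particles}

For a probe $\Gamma$, set $\theta(\Gamma;\omega)=1$ if no piece of $\Gamma$ meets a particle of the gas started from $\omega$, and $\theta(\Gamma;\omega)=0$ otherwise. Particles that exist for a single instant count as obstacles. The probe has no effect on the gas. We write $\theta_{u,t}(x,y)$ for this indicator when $\Gamma$ is the single piece of state $y$, on $[u,t)$, that reaches $x$ at time $t$.

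\begin{defi}
The \emph{tagged density} $g=g^\e_A$ is the random function defined, by induction on the mass, by
\begin{equation}\label{eq:g}
g(t,x,y)=f_0^A(x-tv,y)\,\theta_{0,t}(x,y)+\int_0^tG^\e_A[g]\bigl(u,x-(t-u)v,y\bigr)\,\theta_{u,t}(x,y)\dd u,
\end{equation}
where, with $y'$ and $y''$ as in the definition of $Q^+$,
\[
G^\e_A[g](t,x,y)=\frac{\ind_{m\le A}}2\sum_{m'+m''=m}\iint B(y',y'',n)\,g(t,x+\e a'n,y')\,g(t,x-\e a''n,y'')\dd\xi\dd n .
\]
\end{defi}

Induction on the mass shows that $g^\e_A$ is nondecreasing in $A$, that it vanishes for $y\notin Y_A$, and that
\begin{equation}\label{eq:gbound}
0\le g^\e_A\le C,\qquad 0\le G^\e_A[g^\e_A]\le C\qquad\text{on }[0,T].
\end{equation}
Both $\theta$ and $F_A$ factorize over the nodes of a tree. The same induction therefore gives the tree expansion
\begin{equation}\label{eq:gtree}
\int g^\e_A\bigl(t,x(y),y\bigr)\psi(y)\dd y=\int_{\cG_A(t)}F_A(\alpha)\,\theta(\cT_t(\alpha);\omega)\,\psi(y_\gamma)\dd\gamma,\qquad\alpha=(\gamma,x(y_\gamma)),
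\end{equation}
for any measurable map $y\mapsto x(y)$ and any bounded $\psi$. Thus $g^\e_A$ counts the aggregates that could be inserted in the gas without disturbing it.

\subsection{Replacing real particles by tagged ones}

We now compare a sum over the real particles with an integral over the tagged ones. The observable may depend on the gas at the microscopic scale, through further probes attached to the particle. Fix $t\in(0,T]$ and let
\begin{equation}\label{eq:Psi}
\Psi(\alpha;\omega)=\int_Zw(\alpha,z)\,\theta(\Gamma(\alpha,z);\omega)\dd z,\qquad\alpha=(\gamma,x)\in\cG_A(t)\times\T^d .
\end{equation}
We assume that $Z$ has finite measure, that $w$ is bounded uniformly in $\e$, and that $\Psi$ does not depend on the order of the parents in $\gamma$. The probe $\Gamma(\alpha,z)$ lives on $[0,t)$, has a bounded number of pieces with bounded states, and is translated together with $x$. We also assume that, for almost every $(\gamma,z)$, it does not meet $\cT_t(\alpha)$ when $\e$ is small.

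\begin{prop}[Replacement]\label{prop:replace}
The random variables
\[
U=\frac1\mu\sum_{P\text{ $A$-tame}}\Psi(\alpha(P);\omega),\qquad V=\int\theta(\cT_t(\alpha);\omega)\,\Psi(\alpha;\omega)\dd\Lambda_A(\alpha)
\]
satisfy $\E(U-V)^2\to0$ as $\e\to0$. Their second moments are bounded in terms of $A$, $T$, the measure of $Z$ and $\sup|w|$.
\end{prop}

\begin{proof}
The bounds follow from \eqref{eq:mecke}, as does the fact that the diagonal terms of $\E U^2$ contribute $O(\mu^{-1})$. Write $\cT_i=\cT_t(\alpha_i)$ and $\Gamma_i=\Gamma(\alpha_i,z_i)$. By \eqref{eq:mecke} again, $\E V^2$, $\E UV$ and the off-diagonal part of $\E U^2$ are the integrals, against
\[
w(\alpha_1,z_1)\,w(\alpha_2,z_2)\dd z_1\dd z_2\dd\Lambda_A(\alpha_1)\dd\Lambda_A(\alpha_2)\dd\mathbb{P}(\omega),
\]
of the three indicators
\begin{equation}\label{eq:three}
\begin{gathered}
\theta(\cT_1\cup\Gamma_1\cup\cT_2\cup\Gamma_2;\omega),\qquad \ind_{R(\alpha_1)}\,\theta(\Gamma_1\cup\cT_2\cup\Gamma_2;\omega\cup\alpha_1),\\
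\ind_{R(\alpha_1,\alpha_2)}\,\theta(\Gamma_1\cup\Gamma_2;\omega\cup\alpha_1\cup\alpha_2).
\end{gathered}
\end{equation}
It suffices to show that these indicators coincide outside a set of vanishing measure. We discard three events.
\begin{enumerate}
\item For some $i$, the tree $\gamma_i$ is not admissible, or $\Gamma_i$ meets $\cT_i$. The measure tends to $0$ by Proposition~\ref{prop:cycles}, the assumption on $\Gamma$, and dominated convergence.
\item A closed piece of $\cT_1\cup\Gamma_1$ meets a closed piece of $\cT_2\cup\Gamma_2$. This confines $x_1-x_2$ to a set of volume $O(\e^{d-1})$.
\item One of $\cT_1,\cT_2$ is exceptional for $\omega$. The measure tends to $0$ by Proposition~\ref{prop:jumps}.
\end{enumerate}
Assume that none of them occurs. Suppose first that $\theta(\cT_1\cup\cT_2;\omega)=1$. Then the closed pieces do not meet the gas either, since the tubes are not exceptional. By locality, $R(\alpha_1,\alpha_2)$ holds, and the evolution of $\omega\cup\alpha_1\cup\alpha_2$ on $[0,t)$ is the union of the two tubes and of the evolution of $\omega$. As $\Gamma_1\cup\Gamma_2$ avoids the tubes, the first and third indicators in \eqref{eq:three} agree.

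Suppose now that $\theta(\cT_1\cup\cT_2;\omega)=0$. Let $u<t$ be the first time at which a closed piece of the tubes touches a particle of the gas. Since the tubes are not exceptional, neither this piece nor this particle takes part in a merger of its own group at time $u$. In the joint evolution, they cannot both survive the instant $u$. By locality, some merger at time $u$ must then join two different groups, and $R(\alpha_1,\alpha_2)$ fails. The first and third indicators both vanish.

The same argument with $\cT_1$ alone shows that the first and second indicators agree.
\end{proof}

Taking empty probes and using \eqref{eq:gtree}, we obtain, for every continuous function $\varphi$ and every $t\in(0,T]$,
\begin{equation}\label{eq:lln}
\frac1\mu\sum_{P\text{ $A$-tame}}\varphi(x_P(t),y_P)-\int g^\e_A(t)\,\varphi\dd x\dd y\longrightarrow0\quad\text{in }L^2 .
\end{equation}

\subsection{Equation on the tagged density}

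Let $\varphi\in C^1_c([0,T)\times\T^d\times Y)$. For bounded functions $g,h$, compactly supported in $y$, and for $\e\ge0$, define
\begin{multline*}
\cR^\e_A(g,h)=\int f_0^A\varphi(0)\dd x\dd y+\int\bigl[g\,(\partial_t+v\cdot\nabla_x)\varphi+G^\e_A[g]\,\varphi\bigr]\dd t\dd x\dd y\\
-\int B(y,y',n)\,(g\varphi)\bigl(t,x+\e(r+r')n,y\bigr)\,h(t,x,y')\dd t\dd x\dd y\dd y'\dd n .
\end{multline*}
For $\e=0$, the identity $\cR^0_A(g,h)=0$ for all $\varphi$ is the weak form of
\begin{equation}\label{eq:trunc}
\partial_tg+v\cdot\nabla_xg=\ind_{m\le A}Q^+(g,g)-\nu(h)g,\qquad g(0)=f_0^A .
\end{equation}

\begin{prop}[Approximate equation]\label{prop:eq}
The following statements hold, with constants that do not depend on $A'$.
\begin{enumerate}
\item[(a)] For every $\omega$, the function $g^\e_A\ind_{[0,T]}(t)$ has total variation at most $C$ along each line $t\mapsto(t,X+tv,y)$.
\item[(b)] For $\psi\in C^1_c(\T^d\times Y)$, uniformly in $t,t'\in[0,T]$,
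\[
\Bigl|\int\bigl(g^\e_A(t')-g^\e_A(t)\bigr)\psi\Bigr|\le C(1+S_0)|t'-t|+\op .
\]
\item[(c)] For every $A'\ge A$, one has $|\cR^\e_A(g^\e_A,g^\e_{A'})|\le C\eta(A')+\op$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $g=g^\e_A$ and $G=G^\e_A[g]$, and fix $(X,y)\in\T^d\times Y_A$. The set $J$ of the times $t\le T$ at which $X+tv\in O_t(r)$ is a finite union of closed intervals, some of which may be points. By \eqref{eq:g}, the function $g^\sharp$ is left-continuous, starts from $f_0^A(X,y)$, and satisfies
\begin{equation}\label{eq:char}
\mathrm{d}g^\sharp=G^\sharp\ind_{t\notin J}\dd t-\sum_\sigma g^\sharp(\sigma)\,\delta_\sigma ,
\end{equation}
where $\sigma$ runs over the left endpoints of the components of $J$. Since $g^\sharp\ge0$ and its increasing part is bounded by \eqref{eq:gbound}, we get (a).

For (b) and (c) we may assume that $S\le S_0+1$, so that all radii are $O(\e^{1/d})$. Multiply \eqref{eq:char} by a test function $\varphi$ and integrate over $(X,y)$. By \eqref{eq:jumps}, removing the factor $\ind_{t\notin J}$ costs $O(\delta_\e)$. If $\sigma$ is $0$ or a merger time, then $X+\sigma v$ belongs to $O_\sigma(r)$ and not to the interior of $O_{\sigma-}(r)$. These endpoints therefore contribute $O(\delta_\e)$ as well.

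At any other endpoint, the line enters the ball of radius $\e(r+r_P)$ around a particle $P$. This particle is unique for almost every $X$, because spheres with distinct centres meet in a set of zero area. Conversely, at an entrance time that is not a left endpoint, $g^\sharp$ vanishes. The change of variables \eqref{eq:jac} now gives
\begin{equation}\label{eq:exact}
\Bigl[\int g\varphi\Bigr]_{t}^{t'}=\int_t^{t'}\Bigl(\int\bigl[g\,(\partial_t+v\cdot\nabla_x)\varphi+G\varphi\bigr]-\frac1\mu\sum_P\Psi_u(x_P(u),y_P)\Bigr)\dd u+O(\delta_\e),
\end{equation}
where
\[
\Psi_u(x,y')=\iint B(y,y',n)\,(g\varphi)\bigl(u,x+\e(r+r')n,y\bigr)\dd y\dd n .
\]
By \eqref{eq:gbound}, $|\Psi_u(x,y')|\le C\,m'^{\,1-1/d}(1+|v'|)\le CW(y')$. Together with \eqref{eq:S}, this proves (b). By Proposition~\ref{prop:tame}, it also shows that the particles that are not $A'$-tame contribute at most $C\eta(A')+\op$ to \eqref{eq:exact}.

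It remains to treat the $A'$-tame particles. By \eqref{eq:gtree}, $\Psi_u$ has the form \eqref{eq:Psi}, with $A'$ in place of $A$ and $Z=\cG_A(u)\times\Sf^{d-1}$. For $z=(\tilde\gamma,n)$, the probe is the tube of $\tilde\gamma$, placed in contact with the particle at time $u$ with normal $n$. The weight $w$ is the product $BF_A\varphi$, and we take an empty probe where $B=0$. The assumption on the probe holds by Proposition~\ref{prop:cycles}. Proposition~\ref{prop:replace} and \eqref{eq:gtree} then yield, for every $u\in(0,T]$,
\[
\frac1\mu\sum_{P\text{ $A'$-tame}}\Psi_u(x_P(u),y_P)-\int\Psi_u(x,y')\,g^\e_{A'}(u,x,y')\dd x\dd y'\longrightarrow0\quad\text{in }L^2 .
\]
This difference is bounded in $L^2$ uniformly in $u$, so the convergence can be integrated in time. Inserting it in \eqref{eq:exact}, with $t=0$ and $t'=T$, proves (c).
\end{proof}

\section{Geometric control of the exceptional encounters}\label{sec:geom}

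\subsection{Cycles: proof of Proposition~\ref{prop:cycles}}

Consider first the two histories for $\e=0$, with both roots at the origin at time $u$. Adding a vector $\xi$ to the velocities of all the leaves of $\gamma''$ preserves the measure $\mathrm{d}\gamma''$. It shifts each node of $\gamma''$, at time $s$, by $-(u-s)\xi$. Let $x'(s)$ and $x''(s)$ be the positions of a node of $\gamma'$ and of a node of $\gamma''$ before this shift. They coincide after the shift, at some time $s<u$, only if
\[
\xi\in\frac{x''(s)-x'(s)+\Z^d}{u-s}.
\]
As $s$ varies, this describes a countable union of smooth curves, which is negligible because $d\ge2$. By Fubini's theorem, for almost every pair of trees, the two histories have no coincidence during $[0,u)$.

Take such a pair, and choose $h>0$ so small that only the roots exist during $[u-h,u]$, and that $h|v'-v''|<1/4$. On $[0,u-h]$, the closed pieces of the two histories stay at a positive distance from each other when $\e=0$. Positions depend on $\e$ only through shifts of order $\e$, so there is no contact on this interval for small $\e$. For $s\in[u-h,u)$, the distance between the roots is
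\[
\bigl|\e(r'+r'')n-(u-s)(v'-v'')\bigr|>\e(r'+r''),
\]
because $(v'-v'')\cdot n<0$. This proves the first claim. The second one follows by applying it at each node of the tree, from the leaves to the root, and using locality. \qed

\subsection{Jumps: proof of Proposition~\ref{prop:jumps}}

The total mass is at most $\mu S$. Hence $O_{t-}(r)$, and also the union of the enlarged initial balls, have volume at most $C\e^d\mu S=C\e S$.

Consider a merger of masses $m''\le m'$, and let $m=m'+m''$. Compared with the heavier parent, the centre moves by at most $\frac{m''}m\e(r'+r'')\le2\e m''m^{1/d-1}$. The radius grows by $\e(m^{1/d}-m'^{\,1/d})\le\e m''m^{1/d-1}$. The part of the new enlarged ball that lies outside the enlarged ball of this parent has therefore volume at most
\[
C\bigl(\e(m^{1/d}+r)\bigr)^{d-1}\,\e m''m^{1/d-1}\le C\e^dm'' .
\]
These sets, taken over the mergers at time $t$, cover $O_t(r)\setminus O_{t-}(r)$, apart from the initial balls when $t=0$. Each time a leaf belongs to the lighter parent, the mass of the particle containing it at least doubles. The sum of $m''$ over all mergers is thus at most $\mu S\log_2(2+\mu S)$. This proves \eqref{eq:jumps}.

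A tube has fewer than $2A$ pieces, all translated with $x$. If a piece has its first contact at an endpoint $u$ of its interval, its centre is then in $O_u(r)$. If it has its first contact at a merger time $u$ inside its interval, its centre is in $O_u(r)$ and not in the interior of $O_{u-}(r)$. For fixed $\omega$, the set of $x$ for which the tube is exceptional has therefore measure at most $\min(1,C\delta_\e)$. The expectation of this bound tends to $0$. \qed

\subsection{Large aggregates: proof of Proposition~\ref{prop:tame}}

Fix $k\le A$ and $L>0$. For a particle of mass larger than $k$, one has $m^{1-1/d}(1+|v|)\le k^{-1/d}W$. By \eqref{eq:S}, these particles contribute at most $k^{-1/d}S$.

Let $N_1$ be the number of points of $\omega$ outside $E_A$, so that $N_1/\mu=\int_{E_A^c}f_0+\op$. Let $N_2$ be the number of subsets of $\omega\cap E_A$, of total mass at most $A$, that left alone merge into one particle by time $T$ through at least one instantaneous merger. We claim that $\E N_2\le C\e\mu$.

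Indeed, fix $j\le A$ leaves, their states, and a binary tree on them. By locality, the birth time and the trajectory of each node are functions of its own leaves. Translating these leaves together translates the trajectory and does not change the birth time. At each merger, the relative translation of the two parents is confined to a set of volume $O(\e^{d-1})$, since they must meet before time $T$. If the merger is instantaneous, they must meet at the later of their two birth times, and the volume is $O(\e^d)$. The positions of the $j$ leaves thus range over a volume $O(\e\mu^{1-j})$. Since $f_0^A\le A$, the Mecke formula gives the claim.

At any time, there are at most $N_1+N_2$ particles of mass at most $k$ that are not $A$-tame, and they contain at most $k(N_1+N_2)$ leaves. By \eqref{eq:W}, their contribution is at most
\[
\frac{Lk(N_1+N_2)}\mu+\frac1\mu\sum_{(x,y)\in\omega}W(y)\ind_{W(y)>L}.
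\]
The proposition therefore holds with
\[
\eta(A)=k^{-1/d}S_0+Lk\int_{E_A^c}f_0+\int_{W>L}Wf_0 .
\]
As $\int_{E_A^c}f_0\to0$, this tends to $0$ if $k$ and $L$ tend to infinity slowly enough with $A$. \qed

\section{Proof of the convergence results}\label{sec:proof}

\subsection{Tightness}

Let $\cK_A$ be the set of functions $g$ on $\R\times\T^d\times Y$ that are supported in $[0,T]\times\T^d\times Y_A$ and satisfy
\begin{equation}\label{eq:class}
0\le g\le C,\qquad\bigl\|g(t,x,y)-g(t-h,x-hv,y)\bigr\|_{L^1}\le Ch\quad\text{for all }h>0 .
\end{equation}
By \eqref{eq:gbound} and Proposition~\ref{prop:eq}(a), we can choose $C$ so that $g^\e_A\ind_{[0,T]}\in\cK_A$ for all $\e$ and all $\omega$. The set $\cK_A$ is compact and metrizable for the weak topology of $L^2$.

\begin{lemm}[Velocity averaging]\label{lem:avg}
The functional $\cR^0_A$ is continuous on $\cK_A\times\cK_{A'}$, and $\cR^\e_A\to\cR^0_A$ uniformly on this set.
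\end{lemm}

\begin{proof}
Let $\psi(y)$ be bounded. We first show that the averages $\rho=\int g\psi\dd y$, for $g\in\cK_A$, form a relatively compact subset of $L^2(\R\times\T^d)$. For $h\le1$, set
\[
\rho_h(t,x)=\frac1h\int_0^h\!\!\int g(t-u,x-uv,y)\,\psi(y)\dd y\dd u .
\]
By \eqref{eq:class}, $\|\rho-\rho_h\|_{L^2}\le C\sqrt h$. Taking the Fourier transform in $(t,x)$ and using the Cauchy--Schwarz inequality,
\[
|\hat\rho_h(\tau,k)|^2\le C\int|\hat g(\tau,k,y)|^2\dd y\ \int_{|v|\le A}\min\Bigl(1,\frac{2}{h|\tau+k\cdot v|}\Bigr)^2\dd v .
\]
For fixed $h$, the last factor tends to $0$ as $|\tau|+|k|\to\infty$. The functions $\rho_h$ have a common compact support, so they form a relatively compact set. Letting $h\to0$ gives the same conclusion for $\rho$.

Now let $g_j\to g$ in $\cK_A$, $h_j\to h$ in $\cK_{A'}$, and $\e_j\to0$ with $\e_j\ge0$. The linear term of $\cR^{\e_j}_A(g_j,h_j)$ converges. Up to an error $O(\e_j)$, each quadratic term is a finite sum, over the masses, of integrals of the form
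\[
\int\Phi(t,x,v,v',n)\,g_j(t,x+\e_jcn,m,v)\,\tilde g_j(t,x+\e_jc'n,m',v')\dd t\dd x\dd v\dd v'\dd n .
\]
Here $\tilde g_j$ is $g_j$ or $h_j$, the numbers $c,c'$ are constants, and $\Phi$ is continuous. Approximate $\Phi$ uniformly by finite sums of products $\Phi_0(t,x,n)\psi(v)\psi'(v')$. For such a product, the two velocity averages converge strongly in $L^2$, and so do their translates by $O(\e_j)$. Hence $\cR^{\e_j}_A(g_j,h_j)\to\cR^0_A(g,h)$. Since the sets are compact, this proves both claims.
\end{proof}

\subsection{Identification of the limit: proof of Theorem~\ref{theo:global}}

The family $(g^\e_A\ind_{[0,T]})_{A,T\in\N^*}$ takes its values in a compact metrizable product space. Along a subsequence, it converges in law. The limits are consistent in $T$, and define random functions $g_A$ on $\R_+\times\T^d\times Y$, which are nondecreasing in $A$. Set $f=\sup_Ag_A$.

Applying \eqref{eq:lln} with $\varphi=W$ and using \eqref{eq:S}, we find that $\int Wg^\e_A(t)\le S_0+\op$ for each $t>0$. The left-hand side is bounded, so this can be integrated in time and passed to the limit. Almost surely,
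\begin{equation}\label{eq:fW}
\int Wf(t)\dd x\dd y\le S_0\qquad\text{for almost every }t .
\end{equation}
Since $K\le CWW'$, where $W'=W(y')$, it follows that $\nu(g_{A'})$ increases to $\nu(f)$ in $L^1([0,T]\times\T^d\times Y_A)$ as $A'\to\infty$.

By Proposition~\ref{prop:eq}(c) and Lemma~\ref{lem:avg}, almost surely $|\cR^0_A(g_A,g_{A'})|\le C\eta(A')$. This holds simultaneously for all $A\le A'$ and for a countable dense family of test functions. The constant does not depend on $A'$, and $g_A$ is bounded, so we may let $A'\to\infty$. Thus $g_A$ solves \eqref{eq:trunc} with $h=f$, in the sense of distributions.

The right-hand side of this transport equation is integrable. Hence $g_A$ has a version in $C([0,T];L^1)$ that is absolutely continuous along almost every characteristic, and
\[
g_A^\sharp(t)=f_0^A\,e^{-\int_0^t\nu(f)^\sharp}+\ind_{m\le A}\int_0^tQ^+(g_A,g_A)^\sharp(u)\,e^{-\int_u^t\nu(f)^\sharp}\dd u .
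\]
We use these versions to define $f(t)$ for every $t$. Then \eqref{eq:fW} holds for every $t$, and monotone convergence as $A\to\infty$ gives \eqref{eq:mild}. So $f$ is almost surely a solution on every $[0,T]$.

It remains to identify $f$ with the limit of the empirical measure. Let $0<t<t+h\le T$ and $\psi\in C^1_c(\T^d\times Y)$. Proposition~\ref{prop:tame}, the convergence \eqref{eq:lln} and Proposition~\ref{prop:eq}(b) give
\[
\Bigl|\pi^\e_t[\psi]-\frac1h\int_t^{t+h}\!\!\int g^\e_A(u)\,\psi\dd x\dd y\dd u\Bigr|\le\|\psi\|_\infty\,\eta(A)+C(1+S_0)h+\op .
\]
The time average converges in law, jointly for finitely many pairs $(t,\psi)$, to the same average of $g_A$. As $h\to0$ and then $A\to\infty$, the latter tends to $\int f(t)\psi$, and the error terms vanish. Finally, the sets $\{W\le L\}$ are compact, and $\pi^\e_t(W>L)\le S/L$. The convergence therefore extends to all bounded continuous test functions. \qed

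\subsection{Law of large numbers: proof of Theorem~\ref{theo:lln}}

By Proposition~\ref{prop:unique} below, every limit given by Theorem~\ref{theo:global} coincides with $\bar f$ on $[0,T]$. This limit is deterministic and does not depend on the subsequence, so the whole family converges in probability. Cases (i) and (ii) are proved in Proposition~\ref{prop:exist}. \qed

\appendix
\section{The kinetic coagulation equation}\label{app}

We write $f'=f(y')$, $W'=W(y')$ and $W^\oplus=W(y\oplus y')$. The defect $D=W+W'-W^\oplus$ satisfies $0\le D\le2\min(W,W')$.

\subsection{Weak--strong uniqueness}

Let $f$ be a solution on $[0,T]$. Along almost every characteristic, $\nu(f)$ is integrable, and \eqref{eq:mild} shows that $f$ is absolutely continuous with derivative $Q^+(f,f)-\nu(f)f$. On each mass level, the integral of $W\nu(f)f$ is thus at most that of $Wf_0$ plus that of $WQ^+(f,f)$. By \eqref{eq:W}, the latter is at most the integral of $W\nu(f)f$ over the lower levels. By induction, both collision terms are integrable against $W$ on each level.

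We may therefore test the equation with $W\ind_{m\le k}$. Since
\[
W^\oplus\ind_{m+m'\le k}-W\ind_{m\le k}-W'\ind_{m'\le k}\le-D\,\ind_{m+m'\le k},
\]
letting $k\to\infty$ gives
\begin{equation}\label{eq:diss}
\int Wf(t)+\frac12\int_0^t\!\!\int KD\,ff'\le\int Wf_0 .
\end{equation}
For a strong solution, the bound $K\le CWW'$ makes both collision terms integrable against $W$ over all masses, and \eqref{eq:diss} is an equality.

\begin{prop}\label{prop:unique}
If $\bar f$ is a strong solution on $[0,T]$, then every solution $f$ with the same initial datum is equal to $\bar f$.
\end{prop}

\begin{proof}
Set $p=(\bar f-f)_+$, $q=(f-\bar f)_+$ and $\ell(t)=\|\int W^2\bar f(t)\dd y\|_{L^\infty}$. Since $f\ge\bar f-p\ge0$,
\begin{equation}\label{eq:prod}
\bar f\bar f'-ff'\le p\bar f'+\bar fp' .
\end{equation}
Where $p>0$, one also has
\[
\nu(f)f-\nu(\bar f)\bar f=-\nu(\bar f)p+\bigl(\nu(f)-\nu(\bar f)\bigr)f\le-\nu(\bar f)p+\nu(q)\bar f .
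\]
Along almost every characteristic, we deduce that
\[
(\partial_t+v\cdot\nabla_x)p\le2Q^+(p,\bar f)-\nu(\bar f)p+\nu(q)\bar f .
\]
All the terms on the right are integrable against $W$, by \eqref{eq:strong} and because $p\le\bar f$. Using $W^\oplus-W\le W'$, we get
\[
\int Wp(t)\le\int_0^t\!\!\int K\bigl(W'p\bar f'+W\bar fq'\bigr)\le C\int_0^t\ell\int W(p+q).
\]
Next, we subtract the equality \eqref{eq:diss} for $\bar f$ from the inequality for $f$. With \eqref{eq:prod} and $D\le2W'$, this gives
\[
\int W(q-p)(t)\le\int_0^t\!\!\int KD\,p\bar f'\le C\int_0^t\ell\int Wp .
\]
Hence $\int W(p+q)(t)\le C\int_0^t\ell\int W(p+q)$, and Gronwall's lemma shows that $p=q=0$.
\end{proof}

\subsection{Existence of strong solutions}

\begin{prop}\label{prop:exist}
A strong solution exists in cases (i) and (ii) of Theorem~\ref{theo:lln}.
\end{prop}

\begin{proof}
(i) For the bounded kernel $\min(K,L)$, Picard iteration gives a global nonnegative solution $f_L$ of the homogeneous equation in $L^1(W^2\mathrm{d}y)$. The weights $W$ and $m|v|^2$ are subadditive, so their integrals do not increase. We have $(W^\oplus)^2-W^2-W'^2\le2WW'$ and $K\le C(m+m')(|v|+|v'|)$. Therefore
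\[
\frac{\mathrm{d}}{\mathrm{d}t}\int W^2f_L\le\iint KWW'f_Lf_L'\le C\int W^2f_L\ \int\bigl(W+m|v|^2\bigr)f_0 .
\]
The second moment is thus bounded on $[0,T]$, uniformly in $L$. The measures $f_L(t)\dd y$ are tight, and they are uniformly Lipschitz in time for the total variation norm. Along a subsequence, they converge weakly for every $t$. The bound on the second moment and $K\le CWW'$ allow us to pass to the limit in the equation. The limit is a measure solution, bounded above by $f_0+\int_0^tQ^+$, and so it is absolutely continuous by induction on the mass. Its density satisfies \eqref{eq:mild} and \eqref{eq:strong}.

(ii) Theorem~\ref{theo:global} provides a solution $f$. Dropping the exponentials in \eqref{eq:mild} and arguing by induction on the mass, we get $f(t,x,y)\le H(t,y)$, where $H=F_0+\int_0^tQ^+(H,H)$. Expand $H$ over trees with $j$ labelled leaves, and let $\Sigma$ be the sum of $W$ over these leaves. Order the $j-1$ mergers in time. At each of them, the sum of $K$ over all the available pairs is at most $C\Sigma^2$. Since $\Sigma^{2j}\le(2j)!\,\lambda^{-2j}e^{\lambda\Sigma}$,
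\[
\int W^2H(t)\dd y\le\sum_{j\ge1}\frac{(Ct)^{j-1}}{j!\,(j-1)!}\int\Sigma^{2j}F_0^{\otimes j}\le\sum_{j\ge1}j\,(Ct)^{j-1}\Bigl(\frac4{\lambda^2}\int e^{\lambda W}F_0\Bigr)^j .
\]
This series converges for small $t$, so $f$ is strong on a short time interval.
\end{proof}

\end{document}
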